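\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Mer}{\mathcal{M}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rmk}[Def]{Remark}
\newtheorem{Theo}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem*{Theo*}{Theorem}

\title[Meromorphic families of self-maps of $\PP^1$]{Hyperbolicity and uniform boundedness for meromorphic families of self-maps of $\PP^1$}
\author{Claude}
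\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of the Morton--Silverman conjecture for self-maps of $\PP^1$ over fields of meromorphic functions. The base can be $\C^m$, or any complex manifold with vanishing Kobayashi pseudodistance, and the bound depends only on the degree of the map and of the field extension. We show that the compactified moduli spaces of self-maps with a long marked orbit are Kobayashi hyperbolic modulo a proper closed subset, as are their subvarieties meeting the interior and the small symmetric powers of these. We also obtain a big Picard theorem for families of self-maps. The proofs rest on a lower bound for the Hodge class of the hyperelliptic curves branched along an orbit.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preperiodic points in families}
A point is preperiodic for a rational function $f$ if its forward orbit is finite. Morton and Silverman (\cite{MS}) conjectured that for $f$ of degree $d\geq 2$ over a number field $K$, the number of preperiodic points in $\PP^1(K)$ is bounded in terms of $d$ and $[K:\Q]$.

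Over the function field of a complex curve, one replaces $[K:\Q]$ by the gonality and excludes isotrivial maps. In this setting, Doyle and Poonen (\cite{DP}) settle the family $z^d+c$, Doyle and Faber (\cite{DF}) treat further families, and Ji and Xie (\cite{JX}) obtain a bound for every fixed one-parameter family. Looper (\cite{Loo}) deduces the case of polynomials from a higher-dimensional $abc$ conjecture. For torsion points of abelian varieties see the work of Looper--Yap (\cite{LY}) and Gao--Gu (\cite{GG}).

Diophantine statements have a third incarnation, in which the ground field consists of meromorphic functions on $\C$. For abelian varieties with full level structure, this goes back to Nadel (\cite{Nad}) and was developed by Rousseau (\cite{Rou}), Brunebarbe (\cite{Bru}) and Deng (\cite{Den}). For self-maps, a family which stays inside a fixed algebraic curve of the moduli space $M_d$ can be handled by Picard's theorem and \cite{JX}. But a transcendental family may be Zariski dense in $M_d$, which has dimension $2d-2$, and it may degenerate at infinitely many parameters. We know of no earlier uniform bound for such families.

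\subsection{Uniform boundedness}
Write $\Mer(W)$ for the field of meromorphic functions on a connected complex manifold $W$.

\begin{Theo*}[see Theorem \ref{Theo:UBC}]
For $d\geq2$ and $\gamma\geq1$ there is a constant $C(d,\gamma)$ with the following property. Let $W$ have identically vanishing Kobayashi pseudodistance and let $K$ be an extension of $\Mer(W)$ of degree at most $\gamma$. Then a non-isotrivial $f\in K(z)$ of degree $d$ has at most $C(d,\gamma)$ preperiodic points in $\PP^1(K)$.
\end{Theo*}

The main example is $W=\C^m$. Complex tori, rationally connected projective manifolds and K3 surfaces (\cite{KLV}) are also allowed, all with the same constant. The choice $W=\PP^1$ gives the function fields of gonality at most $\gamma$.

No such bound holds over the unit disc $\D$, since all periodic points move holomorphically inside a hyperbolic component. Over $\D$ and over the punctured disc $\D^*$, the presence of many preperiodic points restricts the growth of the family instead.

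\begin{Theo*}[see Theorem \ref{Theo:Picard}]
If $f\in\Mer(\D^*)(z)$ has degree $d$ and more than $C(d,1)$ preperiodic points in $\PP^1(\Mer(\D^*))$, then it is conjugate to a map whose coefficients are meromorphic at the origin.
\end{Theo*}

\subsection{Hyperbolicity of the moduli spaces}
Let $Y_n$ be the moduli space of pairs $(f,z)$, where $f$ has degree $d$ and the orbit of $z$ has exactly $n$ elements. It is a disjoint union of portrait moduli spaces in the sense of \cite{DS}, and it has a natural embedding in $\PP^{2d+1}$. Blanc, Canci and Elkies (\cite{BCE}) show that the surface of quadratic maps with a marked point of period $6$ is of general type.

For large $n$, the open variety $Y_n$ injects into $M_{0,n}$, so it is hyperbolic for a trivial reason. The question is what happens to holomorphic curves which are allowed to cross the boundary.

\begin{Theo*}[see Theorem \ref{Theo:hyp}]
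Let $n\geq n_0(d,\gamma)$, let $Z\subset Y_n$ be a closed subvariety of positive dimension and let $1\leq k\leq\gamma$. Then $\Sym^k\overline Z$ is Kobayashi hyperbolic modulo a proper Zariski closed subset. Every entire curve in $\overline Y_n$ lies in $\overline Y_n\setminus Y_n$.
\end{Theo*}

In particular, all these varieties satisfy the conclusion of the Green--Griffiths--Lang conjecture.

\subsection{The Hodge class of an orbit}
Fix an even number $N$ much smaller than $n$. The first $N$ points of the marked orbit are the branch points of a hyperelliptic curve. We prove that, away from the Latt\`es maps, the Hodge class of this curve exceeds the boundary by an arbitrarily large multiple of $N$ (Propositions \ref{Pro:hodge} and \ref{Pro:big}). The reason is that the orbit must pass through the base points of the iterates of $f$ in nearly the expected proportions. These base points are numerous, by Ingram's lower bound for the critical height (\cite{Ing}).

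Several ingredients have precedents. The estimate on the proportions is a finite-level form of the energy bounds for small points used by Baker (\cite{Bak}). The plan of playing these against a Diophantine inequality for configurations of preperiodic points is due to Looper (\cite{Loo}). The normalization of a marked orbit that we use, and the expression of the order of the resultant as a sum of squares over a degenerating graph, appear in work of Schmitt (\cite[\S3.4, \S5.1]{Sch}). Multiplying the Siegel metric by the norm of a section vanishing at the boundary is the method of \cite{Nad,Rou}. It is applied to symmetric powers in \cite{CCR}, and our extension argument follows \cite{DLSZ}.

\subsection{Plan of the paper}
Section \ref{Sect:moduli} introduces $Y_n$, collects height estimates and treats the Latt\`es curves. Section \ref{Sect:int} contains the intersection theory. In Section \ref{Sect:metric} we turn it into a Schwarz lemma, from which the theorems above are deduced in Section \ref{Sect:main}. Notations are listed in Appendix \ref{App:not}, and three standard analytic facts are recorded in Appendix \ref{App:gen}.

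\section*{Conventions}
The integers $d\geq2$ and $\gamma\geq1$ are fixed. Varieties are complex, subvarieties are irreducible and entire curves are nonconstant. A map over a field $K\supset\C$ is isotrivial if it is conjugate over $\overline K$ to a map with coefficients in $\C$.

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and identify Hermitian metrics with their $(1,1)$-forms. Kobayashi pseudodistances are normalized using $\omega_\D=(1-|t|^2)^{-2}dd^c|t|^2$.

\tableofcontents

\section{Self-maps with a marked orbit}\label{Sect:moduli}

\subsection{The spaces \texorpdfstring{$Y_n$}{Yn}}
The maps of degree $d$ form the open set $\Rat_d\subset\PP^{2d+1}$ where the resultant, a form of degree $2d$, does not vanish. For $f\in\Rat_d$ put $z_i=f^i(0)$.

\begin{Def}
For $n\geq3$, let $Y_n\subset\Rat_d$ be the locally closed set where $z_1=\infty$, $z_2=1$ and the orbit of $0$ has exactly $n$ elements. Its closure in $\PP^{2d+1}$ is denoted by $\overline Y_n$.
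\end{Def}

Suppose $f\in K(z)$ has a point in $\PP^1(K)$ with an orbit of size $n\geq3$. Moving the first three points of this orbit to $0,\infty,1$ conjugates $f$, over $K$, to an element of $Y_n(K)$. A given map has finitely many orbits of size $n$, so $Y_n\to M_d$ has finite fibres.

For $2d+2\leq N\leq n$, the morphism
\[\mu:Y_n\to M_{0,N},\qquad f\mapsto(z_0,\ldots,z_{N-1})\]
is injective, because two maps of degree $d$ which agree at $2d+1$ points are equal.

Let $\mathcal L\subset\Rat_d$ be the Zariski closure of the set of Latt\`es maps. It is defined over $\Q$. Its image in $M_d$ has dimension at most one and consists of flexible Latt\`es maps, with finitely many exceptions (see \cite{Mil}).

\subsection{Heights of families}
By a \emph{family} we mean a smooth connected projective curve $B$ with a nonconstant morphism to $\overline Y_n$ whose image meets $Y_n$. It is \emph{non-Latt\`es} if its generic point is not in $\mathcal L$. We regard the family as a map $f$ over $\C(B)$.

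A point of $\PP^1$, an effective divisor on $\PP^1$ or a rational function, defined over $\C(B)$, gives a morphism from $B$ to a projective space of coefficients. The degree of this morphism is the \emph{height}, written $h(\cdot)$. We abbreviate $h=h(f)>0$. For $t\in B$, the number $\ord_t\Res$ is computed with coefficients that are regular at $t$ and do not all vanish there.

\begin{Lem}\label{Lem:heights}
For every family, all $i\geq0$, $m\geq1$ and $t\in B$ we have
\[h(z_i)\leq3h,\qquad h(f^m)\leq d^mh,\qquad \ord_t\Res(f^m)\leq d^{2m}\ord_t\Res(f).\]
\end{Lem}
\begin{proof}
Write $f=[f_0:f_1]$ with forms in $x,y$. Both $\Res(f)x^{2d-1}$ and $\Res(f)y^{2d-1}$ can be written as $A_0f_0+A_1f_1$, where the $A_i$ have degree $d-1$ in $x,y$ and degree $2d-1$ in the coefficients of $f$. The product formula then gives
\[h(f(z))\geq d\,h(z)-(2d-1)h.\]
At a point of maximal height in the orbit, this yields $h(z)\leq\frac{2d-1}{d-1}h\leq3h$.

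The coefficients of the $m$-th iterate of $(f_0,f_1)$ are forms of degree $\frac{d^m-1}{d-1}$ in those of $f$. Its resultant is, up to sign, the power of $\Res(f)$ with exponent $d^{m-1}\frac{d^m-1}{d-1}$. Removing a common factor from the coefficients only lowers the height and the order of the resultant.
\end{proof}

The next lemma is the only place where we use arithmetic. Let $\hgt$ be the Weil height over $\overline\Q$, let $\widehat\hgt_\varphi$ be the canonical height of $\varphi\in\Rat_d(\overline\Q)$, and let $\hgt_M\geq0$ be an ample height on $M_d$. With implied constants depending only on $d$, we have the standard bound $|\widehat\hgt_\varphi-\hgt|\ll\hgt(\varphi)+1$ and the following two results.
\begin{itemize}
\item Every $\varphi$ has a conjugate of height $\ll\hgt_M(\varphi)+1$ (\cite[p.~103]{Sil}).
\item If $\varphi$ is not a Latt\`es map, then $\hgt_M(\varphi)\ll1+\sum_{c\in\Crit\varphi}\widehat\hgt_\varphi(c)$, where critical points are counted with multiplicity (\cite[Theorem 1]{Ing}).
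\end{itemize}

\begin{Lem}\label{Lem:crit}
There are $c_0,c_1>0$, depending only on $d$, such that for all $n$, all non-Latt\`es families and all $j\geq1$,
\[h_j:=h\big((f^j)_*\Crit f\big)\geq(c_0d^j-c_1)h.\]
\end{Lem}
\begin{proof}
Let $\varphi\in Y_n(\overline\Q)\setminus\mathcal L$ and choose a conjugate $\varphi'$ of height $\ll\hgt_M(\varphi)+1$. The three points corresponding to $0,\infty,1$ are preperiodic for $\varphi'$, so their heights are $\ll\hgt(\varphi')+1$. The same bound follows for the M\"obius transformation conjugating $\varphi'$ to $\varphi$. Hence $\hgt(\varphi)\ll\hgt_M(\varphi)+1$, uniformly in $n$. Combining this with Ingram's theorem and $\widehat\hgt_\varphi\circ\varphi^j=d^j\,\widehat\hgt_\varphi$, we get
\[\sum_{c\in\Crit\varphi}\hgt(\varphi^j(c))\geq(c_0d^j-c_1)\hgt(\varphi)-O_{d,j}(1).\]

If the family is defined over $\overline\Q$, apply this to $\varphi=f_t$ for points $t\in B(\overline\Q)$ with $\hgt(f_t)\to\infty$. The left side divided by $\hgt(f_t)$ tends to $h_j/h$, which gives the claim.

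An arbitrary family is defined over a finitely generated $\overline\Q$-algebra. Specializing at a general closed point gives a non-Latt\`es family over $\overline\Q$ with the same $h$ and $h_j$.
\end{proof}

\subsection{Latt\`es curves}
A subvariety of $Y_n\cap\mathcal L$ of positive dimension is a curve. These curves are controlled by classical modular curves.

\begin{Lem}\label{Lem:lattes}
For $n$ large in terms of $\gamma$, the smooth projective model $X$ of any curve in $Y_n\cap\mathcal L$ has gonality greater than $2\gamma$.
\end{Lem}
\begin{proof}
Over the algebraic closure of $\C(X)$ we have $f(x(P))=x(aP+T)$. Here $x:E\to\PP^1$ is the quotient of an elliptic curve by $\pm1$, the integer $a$ satisfies $a^2=d$, and $2T=0$.

The four branch points of $x$ form the postcritical set of $f$. So $x(O)$ is rational over an extension of $\C(X)$ of degree at most $4$, and $(E,x)$ has a model over this field. After a further extension of degree at most $2$ we have $0=x(P)$ with $P$ rational.

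As $0$ is preperiodic, $P$ has finite order $\ell$. The orbit of $0$ lies in $x(\mathbb ZP+E[2])$, so $\ell\geq n/4$. The $j$-invariant of $E$ is nonconstant, since $Y_n\to M_d$ has finite fibres. Thus a cover of $X$ of degree at most $8$ dominates $X_1(\ell)$, and $8\gon(X)\geq\gon(X_1(\ell))$. The right side tends to infinity with $\ell$ by \cite{Abr}.
\end{proof}

\section{Intersection theory on \texorpdfstring{$Y_n$}{Yn}}\label{Sect:int}

\subsection{Base points of an iterate}
Fix a family $B$ and integers $m\geq1$ and $N$ with $D^3\leq N\leq n$, where $D=d^m$. The iterate $G=f^m$ defines a pencil of curves on $B\times\PP^1$ without fixed components.

Blow up its base points $p_1,\ldots,p_e$, including the infinitely near ones, and let $a_j\geq1$ be their multiplicities. We obtain a smooth surface $\pi:S\to B$ with a morphism $G:S\to\PP^1$.

Let $\sigma_i\subset S$ be the strict transform of the graph of $z_i$, for $0\leq i<N$. Let $J_i$ be the set of $j$ such that this graph passes through $p_j$, and put
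\[\nu_j=\#\{i:j\in J_i\},\qquad x_j=\frac{\nu_j}N,\qquad y_j=\frac{a_j}D,\qquad \iota=\sum_{i\neq i'}\sigma_i\cdot\sigma_{i'}\geq0.\]
The last sum is over ordered pairs.

\begin{Pro}\label{Pro:noether}
We have
\begin{align}
e&\leq2D^2h,\label{eqn:e}\\
\sum_jx_j^2&\leq7h,\label{eqn:square}\\
\sum_j(x_j-y_j)^2+\frac{\iota}{N^2}&\leq\frac{8h}D.\label{eqn:energy}
\end{align}
If the family is non-Latt\`es, then also
\begin{equation}\label{eqn:depth}
\sum_jy_j\geq(c_0m-c_1)h.
\end{equation}
\end{Pro}
\begin{proof}
Let $\xi$ and $F$ be the pullbacks to $S$ of the classes of $B\times\{pt\}$ and $\{pt\}\times\PP^1$. Let $E_j$ be the total transforms of the exceptional curves and let $\Phi=G^*\mathcal O(1)$. Numerically,
\begin{gather*}
\Phi=D\xi+h(G)F-\sum_ja_jE_j,\qquad \sigma_i=\xi+h(z_i)F-\sum_{j\in J_i}E_j,\\
K_{S/B}=-2\xi+\sum_jE_j.
\end{gather*}
Denote by $\alpha$ and $\beta$ the averages of $h(z_i)$ and $h(z_{i+m})$ over $0\leq i<N$. Both lie in $[0,3h]$ by Lemma \ref{Lem:heights}. The relations $\Phi^2=0$ and $\Phi\cdot\sigma_i=h(z_{i+m})$, together with the definition of $\iota$, give
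\begin{align*}
\sum_ja_j^2&=2Dh(G),\\
\sum_ja_j\nu_j&=N\big(D\alpha+h(G)-\beta\big),\\
\sum_j\nu_j(\nu_j-1)&=2N(N-1)\alpha-\iota.
\end{align*}

The first identity and $h(G)\leq Dh$ imply \eqref{eqn:e}. Consequently
\[\frac1{N^2}\sum_j\nu_j\leq\frac eN\leq\frac{2h}D.\]
The third identity now shows that $\sum x_j^2+\iota/N^2\leq2\alpha+2h/D$, which proves \eqref{eqn:square}. Using all three identities, we obtain
\begin{align*}
\sum_j(x_j-y_j)^2+\frac\iota{N^2}&\leq2\alpha+\frac{2h}D-2\Big(\alpha+\frac{h(G)-\beta}D\Big)+\frac{2h(G)}D\\
&=\frac{2h+2\beta}D,
\end{align*}
which proves \eqref{eqn:energy}.

For \eqref{eqn:depth}, consider the generically finite morphism $(\pi,G):S\to B\times\PP^1$. Its ramification divisor is effective, of class $K_{S/B}+2\Phi$, and its horizontal part is the closure of $\Crit G$. Since $\Phi$ is nef and $\Phi^2=0$, we get
\[\sum_ja_j-2h(G)=K_{S/B}\cdot\Phi\geq h(G_*\Crit G).\]
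By the chain rule, $G_*\Crit G=\sum_{j=1}^md^{m-j}(f^j)_*\Crit f$. By Lemma \ref{Lem:crit}, this divisor has height at least $D(c_0m-c_1)h$.
\end{proof}

\subsection{The Hodge class}
Let $N=2g+2$ with $g\geq2$. Taking the double cover branched at the markings gives a morphism $\overline M_{0,N}\to\overline M_g$. Let $\lambda$ be the pullback of the Hodge class, a $\Q$-line bundle.

In terms of the boundary divisors $\delta_I=\delta_{I^c}$ of $\overline M_{0,N}$, the formula of Cornalba and Harris (\cite[Proposition 4.7]{CH}) reads
\begin{equation}\label{eqn:CH}
8\lambda=\sum_{\{I,I^c\}}w(|I|)\,\delta_I,\qquad
w(\nu)=\frac{\nu(N-\nu)}{N-1}-\begin{cases}0,&\nu\text{ even},\\1,&\nu\text{ odd}.\end{cases}
\end{equation}
Note that $w(\nu)\geq0$ for $0\leq\nu\leq N$, and that $w(\nu)=0$ for $\nu=0,1,N-1,N$.

\begin{Pro}\label{Pro:hodge}
For every $M>0$ there is an even $N\geq2d+2$, depending only on $d$ and $M$, such that for all $n\geq N$ and all non-Latt\`es families,
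\[\deg_B\mu^*\lambda\geq MNh.\]
\end{Pro}
\begin{proof}
Choose $m$ with $\frac12(c_0m-c_1)-12\geq8M$, and an even $N\geq D^3$. Note that $D^3\geq2d+2$.

Starting from $B\times\PP^1$, repeatedly blow up points where at least two of the graphs of $z_0,\ldots,z_{N-1}$ meet, until they are disjoint. Each centre lies on a section, so it is a smooth point of its fibre. The result is therefore a family of nodal genus $0$ curves with smooth total space and one node for each centre $p$. This node separates the $\nu(p)$ sections through $p$ from the others. By \eqref{eqn:CH},
\[8\deg_B\mu^*\lambda=\sum_pw(\nu(p)).\]

Every base point $p_j$ with $\nu_j\geq2$ is one of these centres. As $w\geq0$ and $w(0)=w(1)=0$, it follows that
\[8\deg_B\mu^*\lambda\geq\sum_jw(\nu_j)\geq N\sum_j(x_j-x_j^2)-e.\]
Since $y_j\geq1/D$, we have
\[x_j\geq y_j-|x_j-y_j|\geq\frac{y_j}2-\frac{(x_j-y_j)^2}{2y_j}\geq\frac{y_j}2-\frac D2(x_j-y_j)^2.\]
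So $\sum x_j\geq\frac12(c_0m-c_1)h-4h$ by \eqref{eqn:energy} and \eqref{eqn:depth}. Moreover $\sum x_j^2\leq7h$, and $e\leq Nh$ by \eqref{eqn:e}. Altogether,
\[8\deg_B\mu^*\lambda\geq N\Big(\frac{c_0m-c_1}2-12\Big)h\geq8MNh.\qedhere\]
\end{proof}

\subsection{Collisions of orbit points}
From now on we fix
\[M=(2d+1)\gamma+2\gamma^2\]
and the corresponding $N=2g+2$ from Proposition \ref{Pro:hodge}. We also fix a power $D'=d^{m'}\geq16N$ and assume $n\geq D'^3$.

Let $Z\subset Y_n$ be a closed subvariety of positive dimension which is not contained in $\mathcal L$. Choose a smooth projective variety $X$ with a birational morphism to $\overline Z$, such that $z_0,\ldots,z_{n-1}:X\to\PP^1$ and $\mu:X\to\overline M_{0,N}$ are morphisms. On $X$ we have:
\begin{itemize}
\item the pullback $H$ of $\mathcal O(1)$, which is big;
\item the divisor $R\sim2dH$ of the resultant;
\item the divisors $T_{ii'}=\{z_i=z_{i'}\}$, for distinct $i,i'<n$;
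\item the reduced divisor $\partial=\mu^{-1}(\overline M_{0,N}\setminus M_{0,N})$.
\end{itemize}
Blowing up further, we may assume that each ideal sheaf $\mathcal O(-T_{ii'})+\mathcal O(-D'^2R)$ is invertible. Subtracting its divisor from $T_{ii'}$ leaves an effective divisor $T^+_{ii'}$. Along any family $B\to X$ it satisfies
\begin{equation}\label{eqn:plus}
\ord_tT^+_{ii'}=\max\big(0,\ \ord_tT_{ii'}-D'^2\ord_tR\big).
\end{equation}

We will use the following consequence of \cite[Theorem 0.2]{BDPP}: a $\Q$-divisor on $X$ is pseudoeffective if it has nonnegative degree on every irreducible curve meeting a fixed dense open set. We take an open set that maps isomorphically into $Z\setminus\mathcal L$. The normalizations of the curves meeting it are non-Latt\`es families.

\begin{Lem}\label{Lem:boundary}
The class $(2d+1)H-\partial$ is pseudoeffective.
\end{Lem}
\begin{proof}
Put
\[\Xi=R+\frac{2N}{n^2}\sum_{i\neq i'}T^+_{ii'}.\]
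We first check that $\Xi\geq\partial$. Let $P$ be a component of $\partial$ which is not contained in $R$. At a general point of $P$ the map $f$ has degree $d$, and two of $z_0,\ldots,z_{N-1}$ coincide. Then the whole orbit of $0$ has fewer than $N$ elements. By the Cauchy--Schwarz inequality, at least $n^2/N-n\geq n^2/(2N)$ ordered pairs $i\neq i'$ satisfy $z_i=z_{i'}$ there. For each of these pairs $T^+_{ii'}\geq P$, so $\Xi\geq P$.

Now let $B\to X$ be a family. Apply Proposition \ref{Pro:noether} with $m'$ in place of $m$ and with all $n$ points of the orbit. The number of base points over $t\in B$ is at most
\[\sum_{p_j\text{ over }t}a_j^2=\ord_t\Res(f^{m'})\leq D'^2\ord_tR.\]
Here the equality is Noether's formula for the intersection of two general members of the pencil, and the inequality is Lemma \ref{Lem:heights}.

Each blow-up lowers the intersection number of two graphs by at most one. So \eqref{eqn:plus} gives $\deg_BT^+_{ii'}\leq\sigma_i\cdot\sigma_{i'}$. By \eqref{eqn:energy},
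\[\deg_B\Xi\leq2dh+2N\cdot\frac{8h}{D'}\leq(2d+1)h.\]
Thus $(2d+1)H-\Xi$ is pseudoeffective, and the lemma follows.
\end{proof}

\begin{Pro}\label{Pro:big}
The class $L=\mu^*\lambda-2g\gamma\,\partial-3g\gamma^2H$ is big on $X$.
\end{Pro}
\begin{proof}
We have
\[L=(\mu^*\lambda-MNH)+2g\gamma\big((2d+1)H-\partial\big)+cH,\]
where $c=MN-2g\gamma(2d+1)-3g\gamma^2$. This is positive because $N>2g$. The first two summands are pseudoeffective by Proposition \ref{Pro:hodge} and Lemma \ref{Lem:boundary}, and $H$ is big.
\end{proof}

\section{A Schwarz lemma}\label{Sect:metric}
Choose $n_0=n_0(d,\gamma)\geq D'^3$ such that Lemma \ref{Lem:lattes} holds for $n\geq n_0$. For a smooth open set $U\subset Z$, let $U^{[k]}\subset\Sym^k\overline Z$ be the manifold of sets of $k$ distinct points of $U$. Let $\eta$ be the Fubini--Study form of $\PP^{2d+1}$. For $\varphi:\D\to\PP^{2d+1}$, the Nevanlinna characteristic is
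\[T(r,\varphi)=\int_{1/2}^r\frac{ds}s\int_{|t|<s}\varphi^*\eta.\]

\begin{Pro}\label{Pro:schwarz}
Let $n\geq n_0$, let $Z\subset Y_n$ be a closed subvariety of positive dimension and let $1\leq k\leq\gamma$. There are a smooth dense Zariski open set $U\subset Z$ and a Hermitian metric $\Psi$ on $U^{[k]}$ with the following properties.
\begin{enumerate}
\item[(a)] Every holomorphic $\varphi:\D\to\Sym^k\overline Z$ satisfies $\varphi^*\Psi\leq\omega_\D$ on $\varphi^{-1}(U^{[k]})$.
\item[(b)] Every holomorphic $\varphi:\D^*\to\Sym^k\overline Z$ whose image meets $U^{[k]}$ extends holomorphically to $\D$.
\item[(c)] If $k=1$ and $\varphi:\D\to\overline Z$ meets $U$, then $T(r,\varphi)=O(\log\frac1{1-r})$.
\end{enumerate}
\end{Pro}

The rest of this section is the proof. In (a) it is enough to obtain $\varphi^*\Psi\leq C\omega_\D$ with $C$ independent of $\varphi$, as we can rescale $\Psi$.

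\subsection{The Latt\`es case}
If $Z\subset\mathcal L$, let $X$ be the normalization of the curve $\overline Z$ and let $U$ be the smooth locus of $Z$. By Lemmas \ref{Lem:lattes} and \ref{Lem:sym}, the projective manifold $\Sym^kX$ contains no entire curve. Every map $\varphi$ meeting $U^{[k]}$ lifts to it.

By Brody's theorem (\cite[\S3.6]{Kob}), holomorphic discs in $\Sym^kX$ satisfy $\varphi^*\Psi\leq C\omega_\D$ for any fixed Hermitian metric $\Psi$. This gives (a) and (c). Part (b) is Kwack's extension theorem for maps from $\D^*$ to a compact hyperbolic space (\cite[\S6.3]{Kob}).

\subsection{Construction of the metric}
Now suppose $Z\not\subset\mathcal L$, and let $X$ be as in Proposition \ref{Pro:big}.

Over $M_{0,N}$, the Hodge metric on $\lambda$ has curvature $-dd^c\log\det\operatorname{Im}\tau$, where $\tau$ is a period matrix of the double cover. This form is positive definite, because products of holomorphic $1$-forms span the quadratic differentials invariant under the hyperelliptic involution. Let $\omega$ be its pullback to $X\setminus\partial$. Since $\mu$ is injective on $Z$, the form $\omega$ is positive definite on a dense Zariski open set.

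The Hodge metric has logarithmic singularities (\cite{Fal}). In particular, if $\theta$ is a local equation of $\partial$, then the norm of a local frame is bounded by a constant times a power of $1+\big|\log|\theta|\big|$.

Choose $q\geq1$ and a nonzero section $s$ of $qL$. View it as a section of $q(\mu^*\lambda-3g\gamma^2H)$ vanishing to order at least $2qg\gamma$ along $\partial$. Measure it with the Hodge and Fubini--Study metrics, and put
\[\rho=\|s\|^{2/(qg\gamma)}.\]
Then $\rho$ is bounded near $\partial$ by $|\theta|^4$ times a power of the logarithm. Hence
\begin{equation}\label{eqn:rho}
\rho=O(|\theta|^3)\text{ near }\partial,\qquad dd^c\log\rho\geq-\frac{\omega}{g\gamma}+3\gamma\eta\ \text{ on }X\setminus\partial.
\end{equation}
In particular $\rho$ is bounded, and we scale $s$ so that $\rho\leq1$.

For $x,y\in\PP^{2d+1}$ let $[x,y]=\|x\wedge y\|/(\|x\|\,\|y\|)\leq1$ be the chordal distance. It satisfies
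\begin{equation}\label{eqn:chord}
dd^c\log[x,y]^2\geq-\operatorname{pr}_1^*\eta-\operatorname{pr}_2^*\eta.
\end{equation}

Let $U\subset Z$ be a dense Zariski open set over which $X\to\overline Z$ is an isomorphism, $s$ does not vanish and $\omega$ is positive definite. On tuples of distinct points of $U$ define
\[\Psi=\prod_{i=1}^k\rho(x_i)\cdot\prod_{i<j}[x_i,x_j]^6\cdot\sum_{i=1}^k\operatorname{pr}_i^*\omega.\]
This is symmetric and positive definite, so it is a Hermitian metric on $U^{[k]}$.

\subsection{The curvature inequality}
Let $\Sigma$ be $\D$ or $\D^*$, and let $\varphi:\Sigma\to\Sym^k\overline Z$ be nonconstant with image meeting $U^{[k]}$. Then $A=\Sigma\setminus\varphi^{-1}(U^{[k]})$ is closed and discrete.

Normalizing the incidence curve gives a branched cover $p:\Sigma'\to\Sigma$ of degree $k$, possibly disconnected, and a holomorphic map $\Sigma'\to\overline Z$ whose values over $t$ form the cycle $\varphi(t)$. The latter lifts to a holomorphic map $\phi:\Sigma'\to X$, because each component of $\Sigma'$ has image meeting $U$. Let $\phi_1,\ldots,\phi_k$ be its local branches over $\Sigma\setminus A$, and write
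\[\Omega=\sum_i\phi_i^*\omega,\qquad \varphi^*\Psi=e^u\,dd^c|t|^2.\]

\begin{Lem}\label{Lem:curv}
The function $u$ extends to a subharmonic function on $\Sigma$, and
\begin{equation}\label{eqn:curv}
dd^cu\geq\frac1{g\gamma}\,e^udd^c|t|^2+p_*\phi^*\eta.
\end{equation}
\end{Lem}
\begin{proof}
On $\Sigma\setminus A$, the form $\Omega$ is locally pulled back from the Siegel space of genus $gk$, by the block diagonal period matrix. So Lemma \ref{Lem:siegel} applies to it. Together with \eqref{eqn:rho} and \eqref{eqn:chord}, this gives
\[dd^cu\geq\Big(\frac2{gk}-\frac1{g\gamma}\Big)\Omega+\big(3\gamma-3(k-1)\big)\sum_i\phi_i^*\eta.\]
Since $k\leq\gamma$ and $\varphi^*\Psi\leq\Omega$, we obtain \eqref{eqn:curv} on $\Sigma\setminus A$.

It remains to show that $u$ is bounded above near each point of $A$. Then $u$ extends subharmonically, and \eqref{eqn:curv} persists because its right side has no mass on $A$.

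Use a coordinate $t$ centred at such a point. If $p$ is unramified over it and no point above it maps to $\partial$, all factors of $\varphi^*\Psi$ are bounded. In general, Lemmas \ref{Lem:siegel} and \ref{Lem:ahlfors} on a small punctured disc give
\[\Omega=O(|t|^{-2})\,dd^c|t|^2.\]
The other factors are at most $1$, and in the two remaining cases they compensate for this pole.
\begin{itemize}
\item Suppose a point of $\Sigma'$ over $t=0$, of ramification index $r\geq1$, maps to $\partial$. By \eqref{eqn:rho}, each of the $r$ corresponding branches satisfies $\rho(\phi_i)=O(|t|^{3/r})$. So $\prod_i\rho(\phi_i)=O(|t|^3)$.
\item Suppose a point over $t=0$ has ramification index $r\geq2$. Each of the $\binom r2$ pairs of corresponding branches satisfies $[\phi_i,\phi_j]=O(|t|^{1/r})$. So $\prod_{i<j}[\phi_i,\phi_j]^6=O(|t|^{3(r-1)})$.
\end{itemize}
In both cases $e^u=O(|t|)$.
\end{proof}

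\begin{proof}[Proof of Proposition \ref{Pro:schwarz} for $Z\not\subset\mathcal L$]
We may assume that $\varphi$ is nonconstant and meets $U^{[k]}$.

For $\Sigma=\D$, Lemmas \ref{Lem:curv} and \ref{Lem:ahlfors} give $\varphi^*\Psi\leq2g\gamma\,\omega_\D$, which is (a). In particular $u\leq2\log\frac1{1-|t|}+O(1)$. By \eqref{eqn:curv} and Jensen's formula, $T(r,\varphi)$ is at most half the mean of $u$ on $|t|=r$, up to a constant. This proves (c).

For $\Sigma=\D^*$, the same lemmas show that $u+\log|t|^2$ is bounded above near $0$. It therefore extends subharmonically, and $dd^cu$ has finite mass on $0<|t|<1/2$. By \eqref{eqn:curv}, the image of $\Sigma'$ in $\D^*\times\PP^{2d+1}$ has finite area near $t=0$. By Bishop's theorem (\cite{Bis}), its closure in $\D\times\PP^{2d+1}$ is an analytic curve. This curve is finite over $\D$, so $\varphi$ extends. This proves (b).
\end{proof}

\section{Hyperbolicity and uniform boundedness}\label{Sect:main}

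\subsection{Hyperbolicity}
Recall that a complex space is Kobayashi hyperbolic modulo a closed subset if two distinct points have positive pseudodistance unless both lie in that subset.

\begin{Theo}\label{Theo:hyp}
Let $n\geq n_0(d,\gamma)$, let $Z\subset Y_n$ be a closed subvariety of positive dimension and let $1\leq k\leq\gamma$. Then $\Sym^k\overline Z$ is Kobayashi hyperbolic modulo the complement of $U^{[k]}$. Every entire curve in $\overline Y_n$ lies in $\overline Y_n\setminus Y_n$.
\end{Theo}
\begin{proof}
Let $x\in U^{[k]}$ and $y\neq x$. Choose a smooth function $\chi$ with compact support in $U^{[k]}\setminus\{y\}$, such that $\chi(x)>0$ and $|d\chi|_\Psi\leq1$. Extend it by zero to $\Sym^k\overline Z$. By Proposition \ref{Pro:schwarz}(a), $\chi\circ\varphi$ is $1$-Lipschitz for $\omega_\D$ on every holomorphic disc $\varphi$. So every chain of discs from $x$ to $y$ has length at least $\chi(x)$.

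If an entire curve meets $Y_n$, its Zariski closure is of the form $\overline Z$ for a subvariety $Z$ as above. The curve then meets $U$, contradicting the case $k=1$.
\end{proof}

\subsection{Meromorphic families}
Put $C(d,\gamma)=n_0^2d^{n_0}$. A point whose orbit has fewer than $n_0$ elements solves an equation $f^i(z)=f^j(z)$ with $0\leq j<i<n_0$. Each of these has at most $d^i+d^j$ solutions, so there are at most $C(d,\gamma)$ such points.

Let $W$ be a connected complex manifold and let $[K:\Mer(W)]\leq\gamma$. Suppose that $f\in K(z)$ has degree $d$ and more than $C(d,\gamma)$ preperiodic points in $\PP^1(K)$. One of them has an orbit of size $n\geq n_0$, so after a conjugation over $K$ we have $f\in Y_n(K)$.

Let $Z\subset Y_n$ be the closure of the image of $\operatorname{Spec}K\to Y_n$. If $Z$ is a point, then $f$ has constant coefficients. Otherwise, let $k\leq\gamma$ be the number of distinct Galois conjugates of the point $f$ over $\Mer(W)$. All of them lie over the generic point of $Z$, hence in $U$. They define an $\Mer(W)$-point of $U^{[k]}$, and thus a meromorphic map
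\begin{equation}\label{eqn:Theta}
\Theta:W\dashrightarrow\Sym^k\overline Z.
\end{equation}
Outside a proper analytic subset $W_0\subset W$, it is holomorphic with values in $U^{[k]}$. It is nonconstant, since the conjugates of $f$ are not $\C$-points.

\begin{Theo}\label{Theo:UBC}
Let $W$ be a connected complex manifold whose Kobayashi pseudodistance $d_W$ vanishes identically, and let $[K:\Mer(W)]\leq\gamma$. Then every non-isotrivial $f\in K(z)$ of degree $d$ has at most $C(d,\gamma)$ preperiodic points in $\PP^1(K)$.
\end{Theo}
\begin{proof}
Suppose there are more, and consider the map \eqref{eqn:Theta}. Let $\delta:\D\to W$ be holomorphic with $\delta(0)\notin W_0$. Then $\Theta\circ\delta$ is a meromorphic map from a disc to a projective variety, so it is holomorphic. By Proposition \ref{Pro:schwarz}(a), the infinitesimal Kobayashi metric of $W$ is therefore at least $\Theta^*\Psi$ on $W\setminus W_0$.

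By Royden (\cite{Roy}), this infinitesimal metric is upper semicontinuous, and $d_W$ is the infimum of the lengths of piecewise $C^1$ paths. A path with endpoints outside $W_0$ can be $C^1$-approximated by paths with the same endpoints which avoid $W_0$, since $W_0$ has real codimension at least $2$. Hence
\[d_W(w,w')\geq d_\Psi\big(\Theta(w),\Theta(w')\big)\qquad\text{for }w,w'\notin W_0,\]
where $d_\Psi$ is the Riemannian distance on $U^{[k]}$. As $\Theta$ is nonconstant, this contradicts $d_W\equiv0$.
\end{proof}

\begin{Theo}\label{Theo:Picard}
Let $f\in K(z)$ have degree $d$ and more than $C(d,\gamma)$ preperiodic points in $\PP^1(K)$.
\begin{enumerate}
\item If $[K:\Mer(\D^*)]\leq\gamma$, then $f$ is conjugate over $K$ to a map whose coefficients are algebraic over $\Mer(\D)$. For $K=\Mer(\D^*)$, they can be taken in $\Mer(\D)$.
\item If $K=\Mer(\D)$, then $f$ is conjugate over $K$ to a map whose coefficients have Nevanlinna characteristic $O(\log\frac1{1-r})$.
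\end{enumerate}
\end{Theo}
\begin{proof}
Conjugate $f$ into $Y_n(K)$ as above, and normalize one coefficient to be $1$. If $Z$ is a point, there is nothing to prove. Otherwise the map \eqref{eqn:Theta} is holomorphic, since its source is a curve.

In the first case, it extends to $\D$ by Proposition \ref{Pro:schwarz}(b), so it is an $\Mer(\D)$-point of $\Sym^k\overline Z$. The morphism $\overline Z^k\to\Sym^k\overline Z$ is finite, and it is the identity for $k=1$. This gives the claim.

The second case is Proposition \ref{Pro:schwarz}(c).
\end{proof}

\begin{Rmk}
We have not made $n_0(d,\gamma)$ explicit, as it depends on the constants in Ingram's theorem. The open set $U$ comes from a section of a big line bundle, and we do not claim that one can take $U=Z$ in Theorem \ref{Theo:hyp}.
\end{Rmk}

\appendix

\section{Notations}\label{App:not}
\noindent\begin{tabular}{@{}p{0.2\linewidth}p{0.75\linewidth}@{}}
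$\Mer(W)$ & the field of meromorphic functions on $W$\\
$Y_n$ & normalized maps for which $0$ has an orbit of size $n$\\
$z_i$ & the point $f^i(0)$\\
$\mathcal L$ & the Zariski closure of the Latt\`es locus\\
$h$ & the degree of a family in $\PP^{2d+1}$\\
$N=2g+2$ & the number of orbit points used as branch points\\
$\mu$ & the map $f\mapsto(z_0,\ldots,z_{N-1})$ to $\overline M_{0,N}$\\
$\lambda$, $\omega$ & the hyperelliptic Hodge class and the pullback of its curvature\\
$H$, $\eta$ & the hyperplane class and the Fubini--Study form\\
$\partial$ & the reduced preimage in $X$ of the boundary of $\overline M_{0,N}$\\
$U^{[k]}$, $\Psi$ & the configuration space and metric of Proposition \ref{Pro:schwarz}
\end{tabular}

\section{Generalities}\label{App:gen}

\begin{Lem}[Ahlfors--Schwarz]\label{Lem:ahlfors}
Let $u$ be subharmonic with $dd^cu\geq c\,e^udd^c|t|^2$ as currents, where $c>0$. If its domain is $\D$, then $e^u\leq\frac2{c(1-|t|^2)^2}$. If its domain is $\D^*$, then $e^u\leq\frac1{2c|t|^2\log^2|t|}$.
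\end{Lem}
\begin{proof}
For $\D$ see \cite[Lemma 3.2]{Dem}. The case of $\D^*$ follows by passing to the universal cover.
\end{proof}

\begin{Lem}\label{Lem:siegel}
Let $\tau$ be a nonconstant holomorphic map from a disc to the Siegel space of genus $r$, and write $-dd^c\log\det\operatorname{Im}\tau=b\,dd^c|t|^2$. Then $\log b$ is subharmonic and
\[dd^c\log b\geq\frac2r\,b\,dd^c|t|^2.\]
\end{Lem}
\begin{proof}
The zeros of $b$ are isolated and $\log b$ is bounded above near them. So it suffices to work at a point where $b\neq0$, say $t=0$.

By homogeneity, we may pass to the bounded model and assume that the map is a symmetric matrix $Q(t)=Q_1t+O(t^2)$. The potential is
\[-\log\det(1-Q\overline Q)=\tr(Q\overline Q)+\tfrac12\tr\big((Q\overline Q)^2\big)+\cdots,\]
so
\[b=\tr(Q'\overline{Q'})+2|t|^2\tr\big((Q_1\overline Q_1)^2\big)+O(|t|^3).\]
The logarithm of the first term is subharmonic. At $t=0$ we therefore get
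\[\frac{\partial^2\log b}{\partial t\,\partial\bar t}\geq\frac{2\tr\big((Q_1\overline Q_1)^2\big)}{\tr(Q_1\overline Q_1)}\geq\frac2r\tr(Q_1\overline Q_1)=\frac2r\,b.\qedhere\]
\end{proof}

\begin{Lem}\label{Lem:sym}
If $X$ is a smooth projective curve with $\gon(X)>2k$, then $\Sym^kX$ contains no entire curve.
\end{Lem}
\begin{proof}
We adapt the argument of Frey (\cite{Fre}). The map $\Sym^kX\to\operatorname{Pic}^k(X)$ is injective. By the Bloch--Ochiai theorem (\cite[\S3.9]{Kob}), an entire curve would force its image to contain a translate $\zeta+A$ of a nonzero abelian subvariety.

For each $\alpha\in A$, both $\zeta+\alpha$ and $\zeta-\alpha$ are then classes of effective divisors. The sums of these divisors give infinitely many members of the linear system $|2\zeta|$, which has degree $2k$. This contradicts $\gon(X)>2k$.
\end{proof}

\end{document}
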